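\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newenvironment{proof}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}

\begin{document}

\title{Complete submanifolds of $\mathbb{R}^{n}$ with bi-Lipschitz parametrizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a complete $m$-dimensional immersed submanifold of $\R^n$ with small total curvature $\int_M|\alpha|^m dV$ is the image of an $m$-plane under a bi-Lipschitz homeomorphism of $\R^n$ with constant close to one. We also show that the graph of any function with second derivatives in $L^m(\R^m)$ is a bi-Lipschitz image of a hyperplane. This extends to all dimensions the parametrization theorems of Toro and of M\"uller and \v{S}ver\'ak for surfaces. Both results come from a Reifenberg type criterion in which the flatness is bounded by a power of a finite measure and need not be square summable over the scales.
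\end{abstract}

\section{Introduction}

Let $M$ be a surface in $\R^n$ whose second fundamental form $\alpha$ is square integrable. Its tangent planes need not have a modulus of continuity controlled by $\int_M|\alpha|^2dV$. Nevertheless, Toro \cite{toro1} proved that $M$ has controlled bi-Lipschitz charts where this integral is small, and that the graph of a function in $W^{2,2}(\R^2)$ is a Lipschitz manifold. M\"uller and \v{S}ver\'ak \cite{ms} proved that a complete surface with $\int_M|\alpha|^2dV$ small is embedded and has a global conformal bi-Lipschitz parametrization. Fu \cite{fu} and Bonk and Lang \cite{bl} found intrinsic versions, and Bi and Zhou \cite{bz} a version for $2$-varifolds.

In dimension $m\geq3$ the scale invariant integral is $\int_M|\alpha|^mdV$, and to our knowledge it has remained open whether these theorems hold for it. Conformal coordinates are no longer available. Reifenberg's method \cite{reifenberg} gives bi-H\"older charts. Semmes \cite{semmes} parametrized chord-arc hypersurfaces with small constant and asked whether this can be done by bi-Lipschitz maps. Toro \cite{toro2} and David and Toro \cite{dt} obtained bi-Lipschitz charts when the flatness numbers are square summable over the dyadic scales, uniformly in the point. The curvature integral controls only the sum of their $m$-th powers, so this criterion does not apply when $m\geq 3$. Other results in higher dimension assume a Sobolev coframe \cite{hk}, a conformally flat metric \cite{bhs}, or a bound for $\alpha$ in the stronger norm $W^{m/2-1,2}$ \cite{mr}.

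In this paper we answer the question affirmatively in every dimension and codimension. A map $\Phi$ is called $L$-bi-Lipschitz if $L^{-1}|y-y'|\leq|\Phi(y)-\Phi(y')|\leq L|y-y'|$. We write $\|\alpha\|_m=(\int_M|\alpha|^mdV)^{1/m}$.

\begin{theorem}\label{theorem1}
Let $2\leq m<n$. There are $\epsilon>0$ and $C$, depending only on $m$ and $n$, with the following property. Let $\varphi:M^m\to\R^n$ be a complete connected smooth immersed submanifold with $\|\alpha\|_m\leq\epsilon$. Then $\varphi$ is an embedding, and there is a $(1+C\|\alpha\|_m)$-bi-Lipschitz homeomorphism of $\R^n$ that takes $\varphi(M)$ onto $\R^m$.
\end{theorem}

Some smallness is needed, as the catenoids show. For graphs it can be dropped, and the fractional Sobolev spaces with the same scaling can be included.

\begin{theorem}\label{theorem2}
Let $m\geq2$ and let $u:\R^m\to\R$ be continuous. Suppose that either $D^2u\in L^m(\R^m)$, or $u\in W^{1,p}_{\rm loc}$ for some $m<p<\infty$ and
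\[
\int_{\R^m}\int_{\R^m}\frac{|\nabla u(a)-\nabla u(a')|^p}{|a-a'|^{2m}}\,da\,da'<\infty .
\]
Then there is a bi-Lipschitz homeomorphism of $\R^{m+1}$ that takes the graph of $u$ onto $\R^m$. Its constant depends only on $m$ and $\|D^2u\|_{L^m}$ in the first case, and on $m$, $p$ and the integral in the second.
\end{theorem}

Multiplying by a cutoff, we see that the graph of every $u\in W^{2,m}_{\rm loc}$ is a Lipschitz manifold. Observe that $u$ itself need not be Lipschitz: take $u(a)=a_1\log\log(1/|a|)$ near the origin. We do not settle Semmes' question for general chord-arc hypersurfaces.

The idea of the proof comes from Bessa, Jorge and Montenegro \cite{bjm}. They showed that the bound $\rho|\alpha|\leq c<1$ outside a compact set, where $\rho$ is the distance to a point, implies properness and finite topology. Such a bound allows every dyadic annulus to carry the same amount of curvature. Their argument works because everything is measured from one centre, and then the errors made in different annuli are damped geometrically instead of adding up. We apply this principle with many centres. If the curvature in the balls around a point stays comparable over many scales, then it is concentrated near a centre. We normalize the parametrization at that centre at each of those scales, so that the whole range costs no more than one scale. Each change of range halves the remaining curvature, and the costs are summable. No theorem of \cite{bjm} is needed, but a discrete form of their estimate along minimal geodesics also appears in Section \ref{charts}.

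The approximation by smooth submanifolds is Reifenberg's, in the zero set form used in \cite{fmn}. The choice of centres is related to the concentration arguments familiar from bubbling analysis. A linear relative of the result is the theorem of Bourgain and Brezis \cite{bb}, in which a nonlinear construction gives bounded solutions at a critical exponent.

\section{Proof of Theorem \ref{theorem1}}

\subsection{Flatness controlled by a measure}

Let $\Sigma\subset\R^n$ be closed, and let $B(x,r)$ denote an open ball. For $x\in\Sigma$, let $\theta(x,r)$ be the least $t\geq0$ for which there is an affine $m$-plane $P\ni x$ with
\[
\dist(y,P)\leq tr\ \text{ on }\Sigma\cap B(x,r),\qquad
\dist(y,\Sigma)\leq tr\ \text{ on }P\cap B(x,r).
\]
Given a finite Borel measure $\mu$ on $\R^n$ and $0<\gamma\leq1$, set
\[
b(x,r)=\Big(\sup_{R\geq r}\frac rR\,\mu(B(x,R))\Big)^{\gamma},\qquad
\tau=\mu(\R^n)^{\gamma}.
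\]
Then $b\leq\tau$. Moreover $b(x',r')\leq C(\lambda)\,b(x,r)$ whenever $|x-x'|\leq\lambda r$ and $r'\leq\lambda r$. We use this without comment. Put $\Lambda=1000$.

\begin{proposition}\label{criterion}
There are $\tau_0>0$ and $C$, depending only on $m,n,\gamma$, such that the following holds when $0\in\Sigma$ and $\tau\leq\tau_0$.
\begin{itemize}
\item[(a)] Suppose that $\theta(x,r)\leq b(x,r)$ for $x\in\Sigma\cap B(0,\Lambda)$ and $0<r\leq\Lambda$. Then there is a $(1+C\tau)$-bi-Lipschitz map $\Phi:B(0,1)\to\R^n$ whose image contains $B(0,1/2)$, with $\Phi(0)=0$ and $\Phi^{-1}(\R^m)=\Sigma\cap B(0,1)$.
\item[(b)] Suppose that $\theta(x,r)\leq b(x,r)$ for all $x\in\Sigma$ and $r>0$. Then there is a $(1+C\tau)$-bi-Lipschitz homeomorphism $\Phi$ of $\R^n$ with $\Phi(\Sigma)=\R^m$.
\end{itemize}
\end{proposition}

The proof takes the next three subsections. In them we assume the hypothesis of (a), the constants $C$ depend only on $m,n,\gamma$, and $\tau_0$ is as small as needed. We write $r_k=2^{-k}$.

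\subsection{The measure has centres}

\begin{lemma}\label{centres}
For each integer $K\geq1$ there are $4r_k$-separated sets $Z_k\subset\Sigma\cap B(0,5)$, $0\leq k<K$, such that for every $x\in\Sigma\cap B(0,5)$
\begin{equation}\label{eqSum}
\sum_{k=0}^{K-1}b(x,r_k)\min\Big\{1,\Big(\frac{\dist(x,Z_k)}{r_k}\Big)^{1/2}\Big\}\leq C\tau .
\end{equation}
The distance to the empty set is taken to be infinite.
\end{lemma}

\begin{proof}
For $k\leq j\leq K$, call a point $x\in\Sigma\cap B(0,5)$ $(k,j)$-heavy if
\[
\mu(B(x,r_j))>\tfrac12\,\mu(B(x,8r_k)).
\]
For fixed $k$, the set of such points grows as $j$ decreases. Take a maximal $4r_k$-separated set of $(k,K)$-heavy points. Enlarge it to a maximal one of $(k,K-1)$-heavy points, and continue down to $j=k$. The result is $Z_k$.

If $x$ is $(k,j)$-heavy, there is a $(k,j)$-heavy $z\in Z_k$ with $|x-z|<4r_k$. The balls $B(x,r_j)$ and $B(z,r_j)$ both lie in $B(x,8r_k)\cap B(z,8r_k)$. If they were disjoint, each would have more mass than the other. Hence
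\begin{equation}\label{eqHeavy}
\dist(x,Z_k)<2r_j\quad\text{ if $x$ is $(k,j)$-heavy.}
\end{equation}

Fix $x$ and put $a_l=\mu(B(x,r_l))$ for $l\in\mathbb{Z}$. This sequence is non-increasing, so the sets
\[
I_i=\{l:\ 2^{-i-1}\mu(\R^n)<a_l\leq2^{-i}\mu(\R^n)\},\qquad i\geq0,
\]
are intervals of integers, possibly empty or unbounded. By the definition of $b$,
\[
b(x,r_k)\leq2\sum_{l\leq k}2^{\gamma(l-k)}a_l^{\gamma}
\leq C\tau\sum_{i\geq0}2^{-\gamma i}c_{ik}.
\]
Here $c_{ik}=1$ if $k\in I_i$, $c_{ik}=2^{\gamma(\max I_i-k)}$ if $I_i\neq\emptyset$ and $k$ lies to its right, and $c_{ik}=0$ otherwise.

Let $w_k$ be the minimum in (\ref{eqSum}). It suffices to show that $\sum_{k=0}^{K-1}c_{ik}w_k\leq C$ for each $i$. The indices to the right of $I_i$ give a geometric series. For the indices $k\in I_i$, let $j=\max(I_i\cap[0,K])$. All but at most three of them satisfy $k-3\in I_i$. For these, $a_j>a_{k-3}/2$, which says that $x$ is $(k,j)$-heavy. By (\ref{eqHeavy}), $w_k\leq2^{(1+k-j)/2}$, and we get a geometric series again.
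\end{proof}

\subsection{$\Sigma$ has smooth approximations}

For a map $F$ on a given set we write $\|F\|_{j,r}=\sum_{i=0}^{j}r^{i-1}\sup|D^iF|$.

For $x\in\Sigma\cap B(0,\Lambda)$ and $0<r\leq1$, let $P_{x,r}$ be a plane realizing $\theta(x,\Lambda r)$. Let $Q_{x,r}$ be the orthogonal projection onto its normal space. Inside $B(x,\Lambda r)$, the sets $\Sigma$ and $P_{x,r}$ are within $Cb(x,r)r$ of each other. Suppose that $x'\in\Sigma\cap B(0,\Lambda)$, $|x-x'|\leq100r$ and $r'\in\{r,r/2\}$. Then $P_{x',r'}\cap B(x',r)$ is within $Cb(x,r)r$ of $\Sigma$, and therefore of $P_{x,r}$. Thus
\begin{equation}\label{eqPlanes}
|Q_{x',r'}-Q_{x,r}|\leq Cb(x,r),\qquad|Q_{x,r}(x'-x)|\leq Cb(x,r)r.
\end{equation}

Let $\{x_i\}$ be a maximal $r$-separated subset of $\Sigma\cap B(0,500)$. On $O=\bigcup_iB(x_i,2r)$ take a smooth partition of unity $\chi_i$, with $\chi_i=0$ outside $B(x_i,3r)$ and $|D^j\chi_i|\leq Cr^{-j}$ for $j\leq4$. By (\ref{eqPlanes}), the symmetric matrix $\sum_i\chi_i(y)Q_{x_i,r}$ is close to a projection of rank $n-m$. Let $\Pi(y)$ be its spectral projection for the eigenvalues greater than $1/2$. Define
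\[
G(y)=\sum_i\chi_i(y)Q_{x_i,r}(y-x_i),\qquad
\Sigma_r=\{y\in O:\ \Pi(y)G(y)=0\}.
\]

Fix $x\in\Sigma\cap B(0,100)$ and write $b=b(x,r)$, $Q=Q_{x,r}$. Use orthonormal coordinates $(y',y'')$ centred at $x$ in which $P_{x,r}=\{y''=0\}$. Consider the cylinder $\{|y'|<50r,\ |y''|<50r\}$. Its part with $|y''|\leq r/2$ lies in $O$. On its intersection with $O$, (\ref{eqPlanes}) gives $r^j|D^j(\Pi-Q)|\leq Cb$ for $j\leq4$ and $\|G-y''\|_{4,r}\leq Cb$. Hence $\|Q\Pi G-y''\|_{4,r}\leq Cb$. Since $Q$ is injective on the range of $\Pi$, the maps $\Pi G$ and $Q\Pi G$ have the same zeros there. The contraction principle and the implicit function theorem show that, in the cylinder,
\begin{equation}\label{eqGraph}
\Sigma_r=\{(y',v(y')):|y'|<50r\},\qquad\|v\|_{4,r}\leq Cb .
\end{equation}
In particular, each point of $\Sigma\cap B(0,50)$ is within $C\tau r$ of $\Sigma_r$, and each point of $\Sigma_r\cap B(0,50)$ is within $C\tau r$ of $\Sigma$.

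If $|y'|<40r$ and $|y''|<r$, the point $R_r(y)=(a,v(a))$ of $\Sigma_r$ nearest to $y$ is determined by the equation $a=y'+Dv(a)^{T}(y''-v(a))$. Therefore
\begin{equation}\label{eqNearest}
\|R_r-(y',0)\|_{2,r}\leq Cb
\end{equation}
on this set. By (\ref{eqPlanes}), $\Sigma_{r/2}$ is a graph with the bounds (\ref{eqGraph}) over $\{|y'|<20r\}$ in the same coordinates. Likewise $R_{r/2}$ satisfies (\ref{eqNearest}) on $\{|y'|<15r,\ |y''|<r/3\}$.

The next lemma passes from one scale to the next by a map that is an infinitesimal isometry at prescribed points.

\begin{lemma}\label{step}
Let $0<r\leq1$ and let $Y\subset\Sigma_{r/2}\cap B(0,6)$ be $3r$-separated. There is a smooth map $h:B(0,10)\to\R^n$ with the following properties.
\begin{itemize}
\item[(i)] $h(y)=y$ if $\dist(y,\Sigma)\geq2r$. For each $x\in\Sigma\cap B(0,20)$ we have $\|h-\id\|_{2,r}\leq Cb(x,r)$ on $B(x,10r)\cap B(0,10)$.
\item[(ii)] $h(y)\in\Sigma_r$ if and only if $y\in\Sigma_{r/2}$.
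\item[(iii)] $Dh(p)$ is orthogonal for every $p\in Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta$ be a fixed smooth function that equals $1$ near $0$ and vanishes on $[1/25,\infty)$. On $B(0,20)$ put
\[
\phi(y)=y+\zeta\big(r^{-2}\dist(y,\Sigma_{r/2})^2\big)\big(R_r(y)-R_{r/2}(y)\big).
\]
By (\ref{eqNearest}), $\phi$ satisfies (i), and the same bounds hold throughout $B(0,20)$. In particular $|D\phi-I|\leq C\tau$, so $\phi$ is injective.

On $\Sigma_{r/2}$ we have $\phi=R_r$, which takes values in $\Sigma_r$. Conversely, suppose that $y\in B(0,10)$ and $\phi(y)\in\Sigma_r$. Use the coordinates above at a point $x\in\Sigma$ within $r$ of $\phi(y)$. There $\phi$ induces a map between the bases of the two graphs, and this map moves each point of $\{|y'|\leq3r\}$ by at most $C\tau r$. By Brouwer's theorem, $\phi(y)$ is the image of a point of $\Sigma_{r/2}$. By injectivity that point is $y$. So $\phi$ satisfies (ii).

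Now fix $p\in Y$, and write $b=b(p,r)$ and $T=T_p\Sigma_{r/2}$. Take orthonormal coordinates centred at $p$ in which $T=\{y''=0\}$. Since $|D\phi(p)-I|\leq Cb$, the Gram--Schmidt process gives an upper triangular matrix $E$ with $|E|\leq Cb$ such that $D\phi(p)(I+E)$ is orthogonal. Note that $E(T)\subset T$.

In $B(p,2r)$ the set $\Sigma_{r/2}$ is the graph of a map $w$ with $w(0)=0$, $Dw(0)=0$ and $\|w\|_{2,r}\leq Cb$. Put
\[
\Gamma(y)=(y',y''-w(y')),\qquad S(y)=y+\zeta(r^{-2}|y|^2)Ey .
\]
The map $S$ is a diffeomorphism that preserves $T$. Hence $\sigma_p=\Gamma^{-1}\circ S\circ\Gamma$, extended by the identity, is a diffeomorphism supported in $B(p,r)$ that preserves $\Sigma_{r/2}$. It satisfies
\[
\sigma_p(p)=p,\qquad D\sigma_p(p)=I+E,\qquad\|\sigma_p-\id\|_{2,r}\leq Cb .
\]
The balls $B(p,r)$, $p\in Y$, are disjoint. Let $\sigma$ be the product of the maps $\sigma_p$. Then $h=\phi\circ\sigma$ has the three properties.
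\end{proof}

\subsection{The distortion is bounded}

We now prove Proposition \ref{criterion}. Fix $K$, and let $Z_k$ be the sets of Lemma \ref{centres}. For $z\in Z_k$ put $z^*=R_{r_K}(z)$, so that $z^*\in\Sigma_{r_K}$ and $|z^*-z|\leq C\tau r_K$.

We define maps $F_K,F_{K-1},\ldots,F_0$ on $B(0,6)$, going from the finest scale to the coarsest. Let $F_K=\id$. Given $F_{k+1}$, let $h_k$ be the map of Lemma \ref{step} for
\[
r=r_k,\qquad Y=\{F_{k+1}(z^*):z\in Z_k\},
\]
and put $F_k=h_k\circ F_{k+1}$. Since $h_k$ moves points by at most $C\tau r_k$, we have inductively
\begin{equation}\label{eqMove}
|F_k(y)-y|\leq C\tau r_k,\qquad F_k(y)\in\Sigma_{r_k}\iff y\in\Sigma_{r_K},
\end{equation}
with $C$ independent of $k$ and $K$. Thus at each stage $Y$ is a $3r_k$-separated subset of $\Sigma_{r_{k+1}}\cap B(0,6)$, as required.

We first need a crude estimate:
\begin{equation}\label{eqHolder}
|F_{k+1}(y)-F_{k+1}(\tilde y)|\leq C\,(r_k|y-\tilde y|)^{1/2}\quad\text{ if }|y-\tilde y|\leq5r_k .
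\end{equation}
Let $s=|y-\tilde y|>0$, and let $j$ be the largest integer in $[k+1,K]$ with $s\leq10r_j$. Either $F_j=\id$ or $s>5r_j$. In both cases $|F_j(y)-F_j(\tilde y)|\leq2s$, by (\ref{eqMove}). Each $h_l$ is $\sqrt2$-Lipschitz and $2^{j-k}\leq10r_k/s$, so (\ref{eqHolder}) follows.

Fix $y\in B(0,2)$. Let $x\in\Sigma$ be a nearest point to $y$, and put $d=|x-y|$. Note that $x\in B(0,4)$. Let $t_k$ be the distance, in the operator norm, from $Dh_k(F_{k+1}(y))$ to the orthogonal group. By Lemma \ref{step}(i), $t_k=0$ if $d>3r_k$, and $t_k\leq Cb(x,r_k)$ otherwise.

Suppose that $d\leq3r_k$ and that some $z\in Z_k$ has $|x-z|\leq r_k$. The derivative $Dh_k$ is orthogonal at $F_{k+1}(z^*)$, and $|D^2h_k|\leq Cb(x,r_k)/r_k$ on the segment from this point to $F_{k+1}(y)$. So (\ref{eqHolder}) gives
\[
t_k\leq Cb(x,r_k)\Big(\frac{|y-z^*|}{r_k}\Big)^{1/2}
\leq Cb(x,r_k)\Big(\frac{|x-z|+d+r_K}{r_k}\Big)^{1/2}.
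\]
Consequently, whenever $d\leq3r_k$,
\[
t_k\leq Cb(x,r_k)\min\Big\{1,\Big(\frac{\dist(x,Z_k)}{r_k}\Big)^{1/2}\Big\}
+C\tau\Big(\frac d{r_k}\Big)^{1/2}+C\tau\Big(\frac{r_K}{r_k}\Big)^{1/2}.
\]
Summed over these $k$, the last two terms are geometric series, and the first is bounded by Lemma \ref{centres}. Hence $\sum_kt_k\leq C\tau$. The singular values of $DF_0(y)$ lie between $\prod(1-t_k)$ and $\prod(1+t_k)$, so they differ from $1$ by at most $C\tau$.

After a rotation we may assume that $P_{0,1}=\R^m$. Let $v$ be the map in (\ref{eqGraph}) for $x=0$ and $r=1$. Let $\Phi_K$ be $F_0$ followed by $(y',y'')\mapsto(y',y''-v(y'))$. On $B(0,2)$ the map $\Phi_K$ is injective, the singular values of its derivative are within $C\tau$ of $1$, and
\[
|\Phi_K-\id|\leq C\tau,\qquad\Phi_K^{-1}(\R^m)=\Sigma_{r_K}\cap B(0,2).
\]
By Brouwer's theorem its image contains the convex set $B(0,3/2)$, which contains $\Phi_K(B(0,1))$. Thus $\Phi_K$ is $(1+C\tau)$-Lipschitz on $B(0,2)$, and so is $\Phi_K^{-1}$ on $B(0,3/2)$.

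As $K\to\infty$, a subsequence converges uniformly on $B(0,1)$ to a $(1+C\tau)$-bi-Lipschitz map $\Phi$. A point $y\in\Sigma\cap B(0,1)$ is within $r_K$ of $\Sigma_{r_K}$, so $\Phi(y)\in\R^m$. Conversely, if $\Phi(y)\in\R^m$, the points $\Phi_K^{-1}(\Phi(y))$ lie in $\Sigma_{r_K}$ and converge to $y$, so $y\in\Sigma$. Subtract $\Phi(0)\in\R^m$ from $\Phi$. We still have $|\Phi-\id|\leq C\tau$, so the image contains $B(0,1/2)$. This proves (a).

The hypothesis of (b) is invariant under dilations. So (a) gives $(1+C\tau)$-bi-Lipschitz maps $\Phi_R$ on $B(0,R)$ that fix $0$, cover $B(0,R/2)$, and satisfy $\Phi_R^{-1}(\R^m)=\Sigma\cap B(0,R)$. Along a sequence $R\to\infty$, these maps and their inverses converge locally uniformly. The limit proves (b).\hfill$\Box$

\subsection{$M$ has charts of every radius}\label{charts}

We return to the immersion $\varphi$ and put $\eta=\|\alpha\|_m\leq\epsilon$. Constants now depend only on $m$ and $n$. We shall choose first a small $\delta>0$ and then $\epsilon$, much smaller. Write $d_M$ and $B_M$ for the distance and the balls of $M$, and $D(s)$ for the ball of radius $s$ about $0$ in $\R^m$. Let $\pi_M(y)$ be the orthogonal projection onto $d\varphi(T_yM)$.

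An {\it $r$-chart at $y\in M$} is a continuous map $\psi:D(r)\to M$ with $\psi(0)=y$ such that $f=\varphi\circ\psi$ is $(1+\delta)$-bi-Lipschitz. By invariance of domain, $\psi$ is an open embedding. Curves in $M$ have the same length as their images, so $\psi$ is also $(1+\delta)$-bi-Lipschitz for $d_M$. Hence
\begin{equation}\label{eqChart}
d_M(y_1,y_2)\leq(1+\delta)^2|\varphi(y_1)-\varphi(y_2)|\ \text{ on }\psi(D(r)).
\end{equation}
Moreover $B_M(y,s/2)\subset\psi(D(s))$ for $s\leq r$, because a path from $y$ that leaves $\psi(D(s))$ has length at least $s/(1+\delta)$.

\begin{lemma}\label{flat}
Let $\psi$ be an $s$-chart at $y$. Put $U=\psi(D(s))$ and $\eta_U=(\int_U|\alpha|^mdV)^{1/m}$. There is an $m$-dimensional linear subspace $T$, with orthogonal projection $\pi$, such that
\begin{itemize}
\item[(i)] $\int_U|\pi_M-\pi|^{2m}dV\leq C\eta_U^{2m}s^m$;
\item[(ii)] $|(I-\pi)(\varphi-\varphi(y))|\leq C\eta_Us$ on $U$;
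\item[(iii)] $\pi(\varphi(U)-\varphi(y))\supset T\cap B(0,s/2)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $|D(\pi_M\circ\psi)|\leq C|\alpha|\circ\psi$ almost everywhere. The Sobolev--Poincar\'e inequality on $D(s)$ gives (i) with the mean value of $\pi_M\circ\psi$ in place of $\pi$. Some value $\pi$ of $\pi_M\circ\psi$ is within $C\eta_U$ of that mean, and (i) follows. Since $|(I-\pi)Df|\leq C|\pi_M\circ\psi-\pi|$, Morrey's inequality with exponent $2m$ gives (ii).

Let $g=\pi(f-f(0))$. By (ii), $g$ changes distances in $D(s)$ by at most $C(\delta+\eta)s$. By polarization,
\[
|\langle g(a),g(a')\rangle-\langle a,a'\rangle|\leq C(\delta+\eta)s^2 .
\]
So the linear map $A:\R^m\to T$ given by $Ae_i=(2/s)\,g(se_i/2)$ is nearly an isometry. Expanding the square gives $|g(a)-Aa|^2\leq C(\delta+\eta)s^2$. Brouwer's theorem, applied to $A^{-1}g$, gives (iii).
\end{proof}

Put $L=20\Lambda$.

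\begin{lemma}\label{double}
If every point of $B_M(x,12Lr)$ has an $r$-chart, then $x$ has a $2r$-chart.
\end{lemma}

\begin{proof}
We may assume that $r=1/4$ and $\varphi(x)=0$. Let $W$ be the closed ball of radius $L$ about $x$, which is compact since $M$ is complete. We shall apply Proposition \ref{criterion}(a) to $\Sigma=\varphi(W)$.

\medskip\noindent{\it Minimal geodesics are almost straight.} We claim that
\begin{equation}\label{eqChord}
d_M(y,y')\leq2|\varphi(y)-\varphi(y')|\quad\text{ for }y,y'\in W.
\end{equation}
If $d_M(y,y')<1/8$, this follows from (\ref{eqChart}). Otherwise cut a minimal geodesic from $y$ to $y'$ into $J\leq64L$ arcs of equal length $t\in[1/32,1/16]$. Let $v_1,\ldots,v_J\in\R^n$ be their chords. Two consecutive arcs lie in the chart at their common endpoint. So (\ref{eqChart}) gives
\[
(1+\delta)^{-2}t\leq|v_i|\leq t,\qquad|v_i+v_{i+1}|\geq2(1+\delta)^{-2}t .
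\]
By the parallelogram law, $|v_{i+1}-v_i|\leq C\sqrt\delta\,t$. Therefore
\[
\Big|\sum_iv_i\Big|\geq Jt\big((1+\delta)^{-2}-CJ\sqrt\delta\big)\geq Jt/2
\]
for $\delta$ small, which proves (\ref{eqChord}). In particular $\varphi|_W$ is an embedding, and $\Sigma\cap B(\varphi(y),s)\subset\varphi(B_M(y,2s))$ for $y\in W$.

\medskip\noindent{\it Small scales.} Let $\nu$ be the image under $\varphi$ of the measure $|\alpha|^mdV$ on $W$. Let $y\in B_M(x,2\Lambda)$ and $s\leq1/16$. Apply Lemma \ref{flat} to the chart at $y$ restricted to $D(4s)$. Then $B_M(y,2s)\subset U\subset W$ and $\varphi(U)\subset B(\varphi(y),5s)$. By (ii) and (iii), the plane $\varphi(y)+T$ shows that
\begin{equation}\label{eqSmall}
\theta(\varphi(y),s)\leq C\,\nu\big(B(\varphi(y),5s)\big)^{1/m}.
\end{equation}

\medskip\noindent{\it Large scales.} For $y\in W$, let $T_y$ and $\pi_y$ be given by Lemma \ref{flat} with $s=1/4$. If $d_M(y,y')\leq1/16$, both charts cover $B_M(y,1/16)$, whose volume is bounded below. So (i) gives $|\pi_y-\pi_{y'}|\leq C\eta$. Following minimal geodesics from $x$ in a bounded number of steps, and using (ii), we get
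\[
|\pi_y-\pi_x|\leq C\eta,\qquad\dist(\varphi(y),T_x)\leq C\eta\qquad\text{for all }y\in W.
\]

Conversely, let $w\in T_x$ with $|w|\leq2\Lambda$, so that $|w/L|\leq1/10$. Start from $y_0=x$. By (ii) and (iii), for $0\leq i<L$ we can choose $y_{i+1}$ in the chart at $y_i$ with
\[
|\varphi(y_{i+1})-\varphi(y_i)-w/L|\leq C\eta .
\]
These points stay in $W$, since $d_M(y_i,y_{i+1})\leq1/2$. Hence $\dist(w,\Sigma)\leq C\eta$. The planes parallel to $T_x$ now show that
\begin{equation}\label{eqLarge}
\theta(z,s)\leq C\eta\quad\text{ for }z\in\Sigma\cap B(0,\Lambda),\ \ 1/16\leq s\leq\Lambda .
\end{equation}

Take $\gamma=1/m$, and let $\mu$ be a large fixed multiple of the sum of $\nu$ and an atom of mass $\eta^m$ at the origin. In the definition of $b$, use $R=5s$ for (\ref{eqSmall}) and $R=2\Lambda$ for (\ref{eqLarge}). We see that the hypothesis of Proposition \ref{criterion}(a) holds, with $\tau\leq C\eta$. For $\epsilon$ small, the resulting map $\Phi$ is $(1+\delta)$-bi-Lipschitz. Then $(\varphi|_W)^{-1}\circ\Phi^{-1}$, restricted to $D(1/2)$, is a $2r$-chart at $x$.
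\end{proof}

Fix $x\in M$ and $r>0$. The closure of $B_M(x,12Lr)$ is compact and $\varphi$ is smooth. So for some $j$, all points of this ball have $2^{-j}r$-charts. We apply Lemma \ref{double} $j$ times, on a smaller ball each time. The total loss of radius is $12Lr(2^{-j}+\cdots+2^{-1})<12Lr$. Hence $x$ has an $r$-chart.

\subsection{$M$ is a bi-Lipschitz image of a plane}

Any two points of $M$ now lie in a common chart, so (\ref{eqChart}) holds on all of $M$. Thus $\varphi$ is a proper embedding and $\Sigma=\varphi(M)$ is closed. We may assume that $0\in\Sigma$. The proof of (\ref{eqSmall}) applies at every point and every scale, with $\nu=\varphi_*(|\alpha|^mdV)$. So Proposition \ref{criterion}(b) applies with $\gamma=1/m$, with $\mu$ a fixed multiple of $\nu$, and with $\tau\leq C\|\alpha\|_m$. This proves Theorem \ref{theorem1}.\hfill$\Box$

\section{Proof of Theorem \ref{theorem2}}

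In the first case put $p=m$ and $w=|D^2u|^m$. In the second put
\[
w(a)=\int_{\R^m}\frac{|\nabla u(a)-\nabla u(a')|^p}{|a-a'|^{2m}}\,da' .
\]
Multiplying $u$ by a positive constant changes its graph $\Sigma$ by a linear map. So we may assume that $\int w$ is as small as we wish, and also that $u(0)=0$.

Fix $x=(a,u(a))$ and $r>0$, and let $D\subset\R^m$ be the ball of radius $3r$ about $a$. The mean oscillation of $\nabla u$ on $D$ is at most $C(\int_Dw)^{1/p}$. In the first case this holds in $L^{2m}$, by the Sobolev--Poincar\'e inequality. In the second it holds in $L^p$, by Jensen's inequality. By Morrey's inequality there is an affine function $\ell$ with $\ell(a)=u(a)$ and
\[
|u-\ell|\leq\beta r\ \text{ on }D,\qquad\text{where }\ \beta=C_0\Big(\int_Dw\Big)^{1/p}\leq1
\]
and $C_0=C_0(m,p)$.

Let $P$ be the graph of $\ell$, and put $\lambda=(1+|\nabla\ell|^2)^{1/2}$. The points of $\Sigma\cap B(x,r)$ are within $\beta r/\lambda$ of $P$. Conversely, take the segment normal to $P$ of half-length $\beta r/\lambda$ centred at a point of $P\cap B(x,r)$. It lies over $D$, and $y''-\ell(y')$ runs from $-\beta r$ to $\beta r$ along it. So it meets $\Sigma$. Thus
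\[
\theta(x,r)\leq\beta/\lambda .
\]

The slope $\lambda$ may be large, but the definition of $b$ allows for this. Let $\mu$ be the image of the measure $4C_0^p\,w(a)\,da$ under $a\mapsto(a,u(a))$, and let $\gamma=1/p$. The part of $\Sigma$ over $D$ lies in $B(x,4\lambda r)$. Therefore
\[
b(x,r)^p\geq\frac{\mu(B(x,4\lambda r))}{4\lambda}\geq\frac{\beta^p}{\lambda}\geq\theta(x,r)^p .
\]
The total mass of $\mu$ is small, so Proposition \ref{criterion}(b) completes the proof.\hfill$\Box$

\end{document}
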